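\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\SD}{\operatorname{SD}}

\begin{document}

\title[Edge Universality in Unitary Multimatrix Models]{Edge Universality in Unitary Multimatrix Models: The Schwinger-Dyson Equations and the Tracy-Widom Law}
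\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a selfadjoint noncommutative Laurent polynomial with scalar or matrix coefficients, and let $E$ be the top of its spectrum in the regular representation of the free group. We prove that, if $E-P$ is irreducible, then the largest eigenvalues of $P$ evaluated at independent Haar unitary matrices converge to the Airy point process on the scale $N^{-2/3}$. The same holds for small Gibbs perturbations of the Haar measure. The hypothesis is generic in every degree, so the operator norm of almost every selfadjoint polynomial in Haar unitary matrices has Tracy-Widom fluctuations. The proof has an algebraic part, in which irreducibility forces a simple branch point of the spectral curve, and a probabilistic part, in which the Schwinger-Dyson equations are followed down to the spacing of the extreme eigenvalues.
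\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The top of the spectrum of a Laurent polynomial}

\subsubsection{}
Write $F$ for the free group on $u_1,\dots,u_m$, where $m\geq2$, and
\[
L=\C\langle u_1^{\pm1},\dots,u_m^{\pm1}\rangle
\]
for its group algebra, with the involution $w^*=w^{-1}$. For $p=\sum_w p_ww$, let $\deg p$ be the largest length of a reduced word occurring in $p$, let $\|p\|_1=\sum_w|p_w|$, and let $\tau_0(p)$ be the coefficient of the empty word.

A selfadjoint $P\in\Mat_n(L)$ acts on $\C^n\otimes\ell^2(F)$ through the regular representation. Throughout, $E$ denotes the maximum of the spectrum of this operator. We may also evaluate $P$ at a tuple $\mathbf U=(U_1,\dots,U_m)\in U(N)^m$. This gives a Hermitian matrix $P(\mathbf U)$, whose eigenvalues we list as
\[
\lambda_1\geq\lambda_2\geq\dots\geq\lambda_{nN}.
\]

\subsubsection{}
Suppose that $\mathbf U$ is Haar distributed, and put $\tr=N^{-1}\Tr$. Voiculescu \cite{V1} showed that the empirical trace $\hat\tau(p)=\tr p(\mathbf U)$ converges to $\tau_0$. Collins and Male \cite{CM} proved the much finer statement that $\lambda_1\to E$. The general quantitative forms of this theorem known to us, such as \cite{CGV}, stop near the scale $N^{-1/2}$. Universality predicts that $\lambda_1-E$ is of order $N^{-2/3}$ and follows the Tracy-Widom law.

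\subsection{The problem with potential}

\subsubsection{}
A selfadjoint $V\in L$ determines the Gibbs law
\begin{equation}\label{eq:Gibbs}
\mu_N^V(\mathrm d\mathbf U)=\frac1{Z_N^V}e^{N\Tr V(\mathbf U)}\mu_N(\mathrm d\mathbf U),
\end{equation}
where $\mu_N$ is the Haar measure of $U(N)^m$. For small $V$, Collins, Guionnet and Maurel-Segala \cite{CGM} proved that $\hat\tau$ converges to the unique tracial solution $\tau_V$ of the Schwinger-Dyson (SD) equations. Guionnet and Novak \cite{GN} obtained the $1/N$ expansion of all cumulants of traces of polynomials, with coefficients given by a topological recursion. Buc-d'Alch\'e \cite{Buc} interpreted these coefficients in terms of maps.

\subsubsection{}
These expansions concern fixed polynomial test functions, and so do not resolve individual eigenvalues. Guionnet and Novak present their work as the macroscopic side of a program in which the SD equations should govern microscopic statistics as well. We carry out the microscopic side for the models \eqref{eq:Gibbs} at the edge of the spectrum.

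\subsection{Main result: edge universality}

\subsubsection{}
Call a square matrix over $L$ \emph{irreducible} if it is not invertible and is not a product of two non-invertible square matrices of the same size. Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy point process with $\beta=2$, so that $\mathfrak a_1$ has the GUE Tracy-Widom distribution.

\begin{thm}\label{thm:main}
Let $P\in\Mat_n(L)$ be selfadjoint, suppose that $E-P$ is irreducible, and let $d\geq1$. There exists $\varepsilon=\varepsilon(P,d)>0$ such that the following holds for every selfadjoint $V\in L$ with $\deg V\leq d$ and $\|V\|_1\leq\varepsilon$, in particular for $V=0$. Let $\nu_V$ be the spectral measure of $P$ with respect to $\Tr\otimes\tau_V$, and let $E_V$ be the maximum of its support.
\begin{enumerate}
\item There is $\alpha>0$ such that, to the left of $E_V$ and close to it, $\nu_V$ has density
\[
\frac\alpha\pi\sqrt{E_V-x}\,\big(1+O(E_V-x)\big).
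\]
\item For every $q\geq1$ there is $C_q$ such that, for all $K,N\geq1$,
\[
\mu_N^V\big\{\lambda_1>E_V+KN^{-2/3}\big\}\leq C_qK^{-q}.
\]
\item For every $r\geq1$, under $\mu_N^V$ and as $N\to\infty$,
\[
(\alpha N)^{2/3}(\lambda_1-E_V,\dots,\lambda_r-E_V)\longrightarrow(\mathfrak a_1,\dots,\mathfrak a_r)\quad\text{in distribution}.
\]
\end{enumerate}
\end{thm}

\begin{remark}
Some hypothesis on $P$ is needed. For $P=u_1+u_1^{-1}$ we have $E-P=(1-u_1)^*(1-u_1)$, and $E-\lambda_1$ is of order $N^{-2}$. We do not classify the reducible cases. Note also that $\varepsilon$ depends on $P$, and that the external sources allowed in \cite{GN} are not considered here.
\end{remark}

\subsubsection{}
Edge universality was known for special polynomials. Figalli and Guionnet \cite{FG} treated perturbative Hermitian multimatrix models, and polynomials in GUE matrices which are small perturbations of a single matrix. Sums of independent unitarily invariant matrices were treated in \cite{Ahn,JP}, and correlated Hermitian matrices satisfying a flatness condition in \cite{AEKS}. For quadratic polynomials in Wigner matrices, the rate $N^{-2/3+o(1)}$ was obtained in \cite{FKN}. Universality in the \emph{bulk} was recently proved for noncomposite polynomials of Wigner matrices \cite{Bulk}. In Theorem \ref{thm:main}, $P$ has any degree, is not assumed close to a solvable case, and is subject to no analytic stability assumption.

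\subsubsection{}
We identify the limit by the theorem of Bourgade and Huang \cite{BH} that loop equations characterize the Airy process. Several other ingredients have precedents. Linearizing the norm problem and reducing it to a finite system goes back to Lehner \cite{Leh}. The Perron-Frobenius mechanism for square root singularities is that of Lalley \cite{Lal}, who considered positive coefficients. The passage to a nonbacktracking operator is an Ihara-Bass transformation, as in \cite{AS,BC}. The link between irreducible polynomials and irreducible pencils appears, for free algebras, in \cite{HKV}. Our moment estimates follow the loop equation method of \cite{BMP} and the treatment of the unstable direction in \cite{AEKS}.

\subsection{Fluctuations of the operator norm}
Irreducibility can usually be read off from the coefficients of top degree.

\begin{prop}\label{prop:generic}
Let $P\in L$ have degree $l\geq1$. Suppose that $P_{u_1^l}P_{u_2^l}$ is nonzero and differs from $P_{u_1^ju_2^{l-j}}P_{u_2^ju_1^{l-j}}$ for each $1\leq j<l$. Then $\lambda-P$ is irreducible for every $\lambda\in\C$.
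\end{prop}

For example, Theorem \ref{thm:main} applies to $\sum_i(u_i+u_i^{-1})$. It also gives the following sharp form of the Collins-Male theorem.

\begin{cor}\label{cor:norm}
Let $l\geq1$. For Lebesgue almost every selfadjoint $P\in L$ of degree at most $l$, there is $\alpha>0$ such that, for Haar distributed $\mathbf U$,
\[
(\alpha N)^{2/3}\big(\|P(\mathbf U)\|-\|P\|_{\ell^2(F)\to\ell^2(F)}\big)\longrightarrow\mathfrak a_1\quad\text{in distribution}.
\]
\end{cor}

\subsection{Organization}
Section \ref{sec:prelim} collects the tools we need. Section \ref{sec:free} studies $P$ in the regular representation, and is the only place where irreducibility is used. In Section \ref{sec:SD} we write the SD equations for the resolvent as one equation in a Banach space, and show that its solution has a simple branch point at $E_V$. Section \ref{sec:matrix} compares the matrix model with this solution and proves Theorem \ref{thm:main}. Proposition \ref{prop:generic} and Corollary \ref{cor:norm} are proved in Section \ref{sec:conseq}.

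\section{Preliminaries}\label{sec:prelim}

\subsection{Words and norms}
Let $S=\{u_1^{\pm1},\dots,u_m^{\pm1}\}$. The symbols $s,t$ always denote elements of $S$, and $|w|$ is the length of $w\in F$. For a scalar or matrix valued function on $F$ we set
\[
\|g\|=\sum_{w\in F}\xi^{-|w|}\|g(w)\|.
\]
The parameter $\xi\geq22m$ will be fixed in Section \ref{sec:SD}. Note that $\sum_{w\neq1}\xi^{-|w|}\leq1/10$, and that $\sum_w|w|^j\xi^{-|w|}<\infty$ for every $j$.

For random quantities, $X=O(a_N)$ means that $\|X\|_{L^q}\leq C_qa_N$ for every finite $q$. Constants may depend on $P$ and $V$, but never on $N$.

\subsection{Integration by parts}
Let $\partial_s:L\to L\otimes L$ be the derivation with
\[
\partial_ss=s\otimes1,\qquad\partial_ss^{-1}=-1\otimes s^{-1},
\]
which annihilates the other letters. We write $\partial_sp=\sum p'\otimes p''$ and $\D_sp=\sum p''p'$. These maps act entrywise on matrices, and extend to resolvents by the product rule. For a trace $\tau$, put
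\[
\SD_s^\tau(p)=\tau\otimes\tau(\partial_sp)+\tau\big((\D_sV)p\big).
\]

For skew-Hermitian $A$, let $\nabla_{s,A}$ be the derivative on $U(N)^m$ along the flow $s\mapsto se^{hA}$, and extend it $\C$-linearly in $A$. Thus $\nabla_{s,A}p=\sum p'Ap''$. Let $p$ be a polynomial in $\mathbf U^{\pm1}$ and entries of resolvents, and let $\X_{s,p}$ be the complex vector field $N^{-2}\nabla_{s,p(\mathbf U)}$. Apply $\nabla_{s,e_{ab}}$ to $p_{ab}\Phi e^{N\Tr V}$, integrate against $\mu_N$, and sum over $a,b$. This gives, for every Lipschitz function $\Phi$,
\begin{equation}\label{eq:IBP}
\E\big[\SD^{\hat\tau}_s(p)\,\Phi+\X_{s,p}\Phi\big]=0.
\end{equation}
Here and below, $\E$ is expectation under $\mu_N^V$.

All our bounds on $\X_{s,p}\Phi$ will use only the operator and Hilbert-Schmidt norms of $p$. They therefore hold for the real and imaginary parts of the vector field separately. In particular, up to a factor $2$, they also bound $\X_{s,p}\bar\Phi$ and, almost everywhere, $\X_{s,p}\|\Phi\|$.

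\begin{lem}\label{lem:moment}
Let $X$ be a $C^1$ function and $\X$ a complex vector field such that $\E[X\Phi+\X\Phi]=0$ for all Lipschitz $\Phi$. Put $\Upsilon=|\X X|+|\X\bar X|$, and let $q\geq1$ be an integer.
\begin{enumerate}
\item We have $\|X\|_{L^{2q}}^2\leq q\|\Upsilon\|_{L^q}$.
\item If $\sigma>0$ is Lipschitz, with $\Upsilon\leq\sigma^2$ and $|\X\sigma|\leq\sigma^2$ almost everywhere, then $\|X/\sigma\|_{L^{2q}}\leq3q$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), take $\Phi=X^{q-1}\bar X^q$ and use H\"older's inequality. For (2), take $\Phi=X^{q-1}\bar X^q\sigma^{-2q}$. Then $A=\|X/\sigma\|_{L^{2q}}$ satisfies $A^{2q}\leq qA^{2q-2}+2qA^{2q-1}$.
\end{proof}

The next lemma is essentially contained in \cite{CGM,GN}. We include a proof in our norm.

\begin{lem}\label{lem:trace}
Given $\xi$ and $d$, let $\deg V\leq d$ and $\|V\|_1\leq\varepsilon$ with $\varepsilon$ small enough. There is a unique tracial state $\tau_V$ on $L$ with $\SD_s^{\tau_V}=0$ for all $s$. Moreover $\|\tau_V-\tau_0\|\leq C\varepsilon$, with $C$ independent of $V$, and $\|\hat\tau-\tau_V\|=O(N^{-1})$.
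\end{lem}

\begin{proof}
Let $\tau,\tau'$ be tracial states and $\delta=\tau-\tau'$. If $w$ is cyclically reduced and ends in $s$, then $\partial_sw$ is $w\otimes1$ plus a signed sum of terms $x\otimes v$, where $w=xv$ is a reduced factorization with $x,v\neq1$. Hence
\[
|\delta(w)|\leq\sum_{w=xv}\big(|\delta(x)|+|\delta(v)|\big)+|\delta((\D_sV)w)|+|\SD_s^\tau(w)-\SD_s^{\tau'}(w)|.
\]
Sum this with the weights $\xi^{-|w|}$. The first two terms contribute at most $(1/5+C\varepsilon)\|\delta\|$. By traciality, the left side gives at least $\frac{10}{11}\|\delta\|$. Thus
\begin{equation}\label{eq:tracestab}
\|\tau-\tau'\|\leq2\sum_s\|\SD_s^\tau-\SD_s^{\tau'}\|.
\end{equation}
Lemma \ref{lem:moment}(1) gives $\SD_s^{\hat\tau}(w)=O((1+|w|)/N)$, so $\|\SD_s^{\hat\tau}\|=O(1/N)$. By compactness, an exact solution $\tau_V$ exists. Since $\tau_0$ solves the equations with $V=0$, the remaining claims follow from \eqref{eq:tracestab}.
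\end{proof}

\subsection{Modules}
We use the theorem of Cohn and Lewin \cite{Cohn,Lewin} that every submodule of a free left $L$-module is free. The rank of a free module is recovered by tensoring with the trivial module $\C$. Elements of $L^k$ are rows, and for $A\in\Mat_k(L)$ we put $\M(A)=L^k/L^kA$. Homomorphisms from $\M(A)$ to a left module $\mathcal H$ correspond to columns $\psi$ with entries in $\mathcal H$ such that $A\psi=0$.

\begin{lem}\label{lem:module}
Let $c\in\Mat_n(L)$ be irreducible.
\begin{enumerate}
\item If $r\in L^n$ and $rc=0$, then $r=0$.
\item Let $\M'\neq0$ have a finite presentation with no more relations than generators. Then every surjection $\M(c)\to\M'$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
The surjection $L^n\to L^nc$ splits. If its kernel is nonzero, then $L^nc$ has rank less than $n$. In that case $c=ab$, where $a$ has a zero column and $b$ a zero row. This proves (1).

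For (2), write $\M'=L^n/I$ with $I\supseteq L^nc$, and also $\M'\cong L^j/I'$ with $I'$ generated by at most $j$ elements. Schanuel's lemma gives $I\oplus L^j\cong L^n\oplus I'$, so the free module $I$ has rank at most $n$. Thus $I=L^nb$ and $c=ab$ for some $a,b\in\Mat_n(L)$. As $\M'\neq0$, the matrix $b$ is not invertible. So $a$ is invertible and $I=L^nc$.
\end{proof}

\subsection{Linearization}
Unitary variables admit a linearization which preserves positivity.

\begin{lem}\label{lem:lin}
There are $k\geq n$, matrices $\Lambda_0=\Lambda_0^*$ and $a_s=a_{s^{-1}}^*$ in $\Mat_k(\C)$, and an invertible $\Gamma\in\Mat_k(L)$ whose first $n$ rows are those of the identity, such that
\[
\Lambda(z):=\Lambda_0(z)-\sum_sa_s\otimes s=\Gamma^*\begin{pmatrix}z-P&0\\0&I\end{pmatrix}\Gamma.
\]
Here $\Lambda_0(z)=\Lambda_0+zJ$, and $J$ projects onto the first $n$ coordinates.
\end{lem}

\begin{proof}
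Suppose that a selfadjoint matrix $A$ over $L$ contains a term $\beta we_{ij}$ and its adjoint, with $|w|\geq2$. Write $w=w_1^{-1}w_2$ with shorter words $w_1,w_2$, and let $r$ be the row $w_1e_i^{\top}-\beta w_2e_j^{\top}$. In
\[
\begin{pmatrix}I&0\\r&1\end{pmatrix}^*\begin{pmatrix}A&0\\0&1\end{pmatrix}\begin{pmatrix}I&0\\r&1\end{pmatrix}=\begin{pmatrix}A+r^*r&r^*\\r&1\end{pmatrix},
\]
that term has been replaced by terms with shorter words. Start from $A=z-P$ and iterate.
\end{proof}

Put $G(z)=(z-P)^{-1}$ and $\G(z)=\Lambda(z)^{-1}$. Then
\begin{equation}\label{eq:GG}
\G(z)=\Gamma_1G(z)\Gamma_1^*+\Gamma_2,
\end{equation}
where $\Gamma_1,\Gamma_2$ are matrices over $L$ which do not depend on $z$. The upper left $n\times n$ block of $\G(z)$ is $G(z)$.

\subsection{Loop equations for the Airy process}
We use the case $\beta=2$ of the edge convergence criterion of Bourgade and Huang, in the following form.

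\begin{thm}[{\cite[\S1.1]{BH}}]\label{thm:BH}
Let $f_N(\omega)=b_N+\sum_j(x_j^N-\omega)^{-1}$, where $b_N\in\R$ and the $x_j^N$ are finitely many random real points. Suppose that for every $r\geq0$, uniformly for $\omega,\omega_1,\dots,\omega_r$ in compact subsets of $\C\setminus\R$,
\[
\E\bigg[\big(f_N(\omega)^2-\omega\big)\prod_{j=1}^rf_N(\omega_j)+\sum_{j=1}^r\partial_{\omega_j}\frac{f_N(\omega)-f_N(\omega_j)}{\omega-\omega_j}\prod_{l\neq j}f_N(\omega_l)\bigg]\longrightarrow0.
\]
Then $\sum_j\delta_{x_j^N}$ converges in distribution to $\sum_j\delta_{\mathfrak a_j}$ in the vague topology.
\end{thm}

\section{The free problem}\label{sec:free}

In this section $P$ acts in the regular representation, and $c=E-P$ is irreducible. For real $z>E$, the operators $G(z)$ and $\G(z)$ are positive. Put $y_0(z)=(\Tr\otimes\tau_0)G(z)$.

\subsection{The Green function at the edge}
We first rule out a hard edge. Let $\mathcal H$ be a Hilbert space ultrapower of $\ell^2(F)^{\oplus n}$, with the left action of $L$.

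\begin{lem}\label{lem:ann}
Let $\psi\neq0$ be a column with $n$ entries in $\mathcal H$ such that $c\psi=0$. Then $\{r\in L^n:r\psi=0\}=L^nc$.
\end{lem}

\begin{proof}
Let $\Pi_s$ be the projection of $\ell^2(F)$ onto the span of the words beginning with $s$. Then $\sum_s\Pi_s\leq1$ and $s\Pi_{s^{-1}}s^{-1}=1-\Pi_s$, and these relations persist on $\mathcal H$. Given a finite dimensional $\mathcal V\subset\mathcal H$, let $\pi_s$ be the projection onto $\mathcal V\cap s\mathcal V$. Since $s\pi_{s^{-1}}s^{-1}=\pi_s$, we have $\Tr\pi_s\Pi_s+\Tr\pi_{s^{-1}}\Pi_{s^{-1}}=\Tr\pi_s$. Therefore
\begin{equation}\label{eq:pingpong}
\sum_{i=1}^m\dim(\mathcal V\cap u_i^{-1}\mathcal V)=\sum_s\Tr\pi_s\Pi_s\leq\dim\mathcal V.
\end{equation}

Now let $r\psi=0$, and let $l$ exceed the degrees of the entries of $r$ and $c$. Take for $\mathcal V$ the span of the vectors $w\psi_a$ with $|w|\leq l$ and $a\leq n$. Let $\M'$ be the quotient of $L\otimes\mathcal V$ by the relations $u_i\otimes v=1\otimes u_iv$, where $v$ runs over a basis of $\mathcal V\cap u_i^{-1}\mathcal V$. By \eqref{eq:pingpong}, there are no more relations than generators. Also $\M'\neq0$, since it maps onto $L\mathcal V$.

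By induction on $|w|$, we have $w\otimes\psi_a=1\otimes w\psi_a$ in $\M'$ for $|w|\leq l$. So the elements $1\otimes\psi_a$ generate $\M'$, and are annihilated by $r$ and by the rows of $c$. Lemma \ref{lem:module}(2) gives $r\in L^nc$.
\end{proof}

\begin{prop}\label{prop:finite}
The function $y_0(z)$ remains bounded as $z\downarrow E$.
\end{prop}

\begin{proof}
Suppose not. The $n$ rows of $y_0(z)^{-1/2}G(z)^{1/2}$ are vectors in $\ell^2(F)^{\oplus n}$. Along an ultrafilter on a sequence $z\downarrow E$, they define a column $\psi$ over $\mathcal H$ of norm one. Since $0\leq cG(z)\leq1$, we have $c\psi=0$. For $x\in L$,
\[
\omega(x)_{ab}:=\lim\frac{\tau_0(G(z)_{ab}\,x)}{y_0(z)}=\langle\psi_b,x\psi_a\rangle.
\]

For $x,v\in L$ we have $\tau_0\otimes\tau_0\,\partial_s(xG(z)v)=0$. Indeed, this holds for large $z$ by the Neumann series, and then by analytic continuation. The terms in which $\partial_s$ falls on $x$ or $v$ are $O(y_0(z))$. Dividing by $y_0(z)^2$, we obtain
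\begin{equation}\label{eq:critical}
\sum_{a',b'}\sum\omega(c_{a'b'}'\,x)_{aa'}\;\omega(v\,c_{a'b'}'')_{b'b}=0\qquad\text{for all }a,b,x,v.
\end{equation}
View $\partial_sc$ as an element of $L^{n\times1}\otimes L^n$, where $L^{n\times1}$ is the space of columns. By Lemma \ref{lem:ann}, the functionals $r\mapsto\langle v^*\psi_b,r\psi\rangle$ on $L^n$ have common kernel $L^nc$. Taking adjoints, the functionals which appear on the first tensor factor in \eqref{eq:critical} have common kernel $cL^{n\times1}$. Hence
\[
\partial_sc\in cL^{n\times1}\otimes L^n+L^{n\times1}\otimes L^nc.
\]

Define bimodule maps $j_i(x\otimes v)=x\otimes v-xu_i^{-1}\otimes u_iv$. They take values in the kernel of the multiplication map $L\otimes L\to L$. Moreover $\sum_ij_i\partial_{u_i}p=p\otimes1-1\otimes p$, since both sides are derivations which agree on the generators. It follows that $c\otimes1-1\otimes c=cX+Yc$, where $X$ is annihilated by multiplication. Writing $\mathbf 1=I_n(1\otimes1)$, this reads
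\[
c(\mathbf 1-X)=(\mathbf 1+Y)c.
\]
By Lemma \ref{lem:module}(1) and $c=c^*$, left multiplication by $c$ is injective on $L^{n\times1}\otimes\M(c)$. So $\mathbf 1-X=Zc$ for some $Z$. Applying multiplication shows that $c$ has a left inverse over $L$. Being selfadjoint, $c$ is then invertible, a contradiction.
\end{proof}

\subsection{Cavity matrices}
Realize $\Lambda(z)$ on the Cayley tree of $F$, with block $-a_s$ in position $(x,xs)$. For $z>E$, let $M$ be the diagonal block of $\G(z)$. Let $M_s$ be the block at $s$ of the inverse of the compression of $\Lambda(z)$ to the words beginning with $s$. Schur's formula gives $0<M_s\leq M$ and
\begin{equation}\label{eq:cavity}
M_s=\Big(\Lambda_0(z)-\sum_{t\neq s^{-1}}a_tM_ta_t^*\Big)^{-1},\qquad M^{-1}=M_s^{-1}-a_s^*M_{s^{-1}}a_s.
\end{equation}
It also shows that the $(1,t)$ block of $\G(z)$ is $Ma_tM_t$.

The matrices $M,M_s$ increase as $z\downarrow E$, and they are bounded by Proposition \ref{prop:finite} and \eqref{eq:GG}. So they have positive definite limits, and \eqref{eq:cavity} holds at $z=E$ too. We call the first system in \eqref{eq:cavity} the \emph{cavity equations}. Its linearization in the $M_s$ is $1-\T_z$, where $\T_z$ is the completely positive map on $\bigoplus_s\Mat_k(\C)$ given by
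\[
(\T_zH)_s=\sum_{t\neq s^{-1}}B_{st}H_tB_{st}^*,\qquad B_{st}=M_sa_t.
\]

\begin{lem}\label{lem:radius}
The spectral radius of $\T_z$ is less than $1$ for $z>E$, and equal to $1$ for $z=E$.
\end{lem}

\begin{proof}
For $z>E$, replace $\Lambda_0$ by $\Lambda_0-hI$ and differentiate at $h=0$. The derivatives $H_s\geq0$ satisfy $H_s-(\T_zH)_s=M_s^2>0$, which gives the first claim. By continuity, the radius is at most $1$ at $E$. If it were smaller, the implicit function theorem would continue the $M_s$, hence $M$ and $y_0$, analytically across $E$. This is impossible, since $E$ lies in the support of $\nu_0$.
\end{proof}

\subsection{Simplicity of the critical eigenvalue}
In the rest of this section, $z=E$ and $\T=\T_E$. Let $\mathbf B$ be the matrix over $L$ with blocks $B_{st}\otimes t$ for $t\neq s^{-1}$, and zero blocks for $t=s^{-1}$.

\begin{lem}\label{lem:ihara}
We have $\M(1-\mathbf B)\cong\M(c)$.
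\end{lem}

\begin{proof}
By Lemma \ref{lem:lin}, $\M(c)\cong\M(\Lambda)$, where $\Lambda=\Lambda(E)$. For columns $\psi$ and $\chi=(\chi_s)$ over any left module, put
\[
(\iota\psi)_s=\psi-M_sa_s^*s^{-1}\psi,\qquad(\Omega\chi)_s=M_s^{-1}\chi_s+a_s^*s^{-1}\chi_{s^{-1}}.
\]
From \eqref{eq:cavity} we find
\[
((1-\mathbf B)\iota\psi)_s=M_s\Lambda\psi,\qquad(\Omega\iota\psi)_s=M^{-1}\psi.
\]
The map $\Omega$ is invertible, because on each pair $\{s,s^{-1}\}$ its Schur complement is $M^{-1}$. If $(1-\mathbf B)\chi=0$, then $(\Omega\chi)_s=\sum_ta_tt\chi_t$ for every $s$, and so $\chi=\iota\psi$ with $\psi=M\sum_ta_tt\chi_t$. Thus $\iota$ is a natural bijection from $\ker\Lambda$ to $\ker(1-\mathbf B)$, and the two modules are isomorphic.
\end{proof}

\begin{prop}\label{prop:simple}
The number $1$ is an algebraically simple eigenvalue of $\T$.
\end{prop}

\begin{proof}
Call a family of subspaces $K_s\subseteq\C^k$ \emph{invariant} if $B_{st}K_t\subseteq K_s$ for all $t\neq s^{-1}$. Every subquotient of invariant families has its own matrices $B'_{st}$ and $\mathbf B'$. Call it \emph{nilpotent} if $\mathbf B'$ is nilpotent. Since distinct nonbacktracking paths spell distinct words, this means that all long products $B'_{s_0s_1}B'_{s_1s_2}\cdots$ vanish.

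Suppose that a row $x$ over $L$ satisfies $x(1-\mathbf B')=x_0$, with $x_0$ a scalar row. That is,
\[
x_t=x_{0,t}+\sum_{s\neq t^{-1}}x_sB'_{st}\,t.
\]
Say that a word occurring in $x_t$ is \emph{bad} if it is nonempty and does not end in $t$. If $w$ is bad, then the longer word $wt^{-1}$ occurs in some $x_s$ with $s\neq t^{-1}$, and is bad there. So there are no bad words. The equation therefore involves no cancellation, and the part of $x$ of degree $j$ is $x_0(\mathbf B')^j$. This has two consequences. First, $x(1-\mathbf B')=0$ implies $x=0$. Second, if $1-\mathbf B'$ has a left inverse, then $\mathbf B'$ is nilpotent.

An invariant family puts $1-\mathbf B$ in the form $\left(\begin{smallmatrix}A_1&*\\0&A_2\end{smallmatrix}\right)$, and projection onto the first block is a surjection $\M(1-\mathbf B)\to\M(A_1)$. By Lemmas \ref{lem:module} and \ref{lem:ihara}, either $\M(A_1)=0$ or this surjection is injective. In the first case, $A_1$ has a left inverse. In the second, every row $(0,r)$ lies in the row space of $1-\mathbf B$. As $xA_1=0$ forces $x=0$, the matrix $A_2$ then has a left inverse. So either the subfamily or the quotient is nilpotent.

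It follows that, in a composition series of invariant families, at most one factor is not nilpotent. In adapted bases, $\T$ is block triangular, with diagonal blocks $H\mapsto(\sum_tB'_{st}H_t(B''_{st})^*)_s$ indexed by pairs of factors. Such a block is nilpotent as soon as one of the two factors is. Hence the nonzero eigenvalues of $\T$, with multiplicities, are those of the completely positive map attached to a single factor.

That map is irreducible, since the factor has no nontrivial invariant subfamily. By the Perron-Frobenius theorem of Evans and H{\o}egh-Krohn \cite{EH}, the spectral radius of an irreducible positive map on a finite dimensional $C^*$-algebra is an algebraically simple eigenvalue. Now apply Lemma \ref{lem:radius}.
\end{proof}

By a \emph{deformation modulo} $\hbar^j$ of a solution of some equations, we mean a solution with coefficients in $\C[\hbar]/(\hbar^j)$ which reduces to it at $\hbar=0$.

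\begin{cor}\label{cor:jets}
The solution of the cavity equations at $z=E$ has no deformation modulo $\hbar^2$ with $z=E+\hbar$. It has no deformation modulo $\hbar^3$ with $z=E$ and nonzero first order term.
\end{cor}

\begin{proof}
Since $\T$ is positive, it has right and left eigenvectors $H,H^\vee\geq0$ for the eigenvalue $1$. By Proposition \ref{prop:simple}, they are unique up to scale and $\sum_s\Tr H_s^\vee H_s>0$.

A deformation of the first kind requires $\sum_s\Tr H_s^\vee M_sJM_s=0$. Choose $h>0$ such that $\Lambda(E+1)-hI=\Lambda(E)+J-hI$ is positive and invertible, and let $M'_s$ be the cavity matrices of this operator. The inequality $A^{-1}\geq A_0^{-1}-A_0^{-1}(A-A_0)A_0^{-1}$ for positive matrices gives
\[
\big((1-\T)(M'_t-M_t)_t\big)_s\geq-M_s(J-hI)M_s.
\]
Pairing with $H^\vee$, we get $\sum_s\Tr H_s^\vee M_sJM_s\geq h\sum_s\Tr H_s^\vee M_s^2>0$. So there is no such deformation.

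In a deformation of the second kind, we may take the first order term to be $H$. The second order term $H'$ then solves $((1-\T)H')_s=H_sM_s^{-1}H_s$. This is impossible, because $H_s^\vee H_s\neq0$ for some $s$, and so $\sum_s\Tr H_s^\vee H_sM_s^{-1}H_s>0$.
\end{proof}

\section{The Schwinger-Dyson equations for the resolvent}\label{sec:SD}

\subsection{The equations}
Let $\LL$ be the Banach space of functions $g:F\to\Mat_k(\C)$ with $\|g\|<\infty$, and put $y(g)=\Tr Jg(1)$. Every $w\neq1$ has a reduced factorization $w=tw'$, where $t$ is its first letter; we keep this notation throughout. With $s=t^{-1}$, we have
\[
\partial_s(w^{-1})=w^{-1}\otimes1+\sum_{w=vx,\ v\neq1}\varsigma(v,x)\,x^{-1}\otimes v^{-1},
\]
where the sum is over reduced factorizations and $\varsigma(v,x)\in\{0,\pm1\}$. For a tracial state $\tau$, define $\F(g,z;\tau)\in\LL$ by
\begin{align*}
\F(g,z;\tau)(1)&=\Lambda_0(z)g(1)-\sum_sa_sg(s^{-1})-I,\\
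\F(g,z;\tau)(w)&=g(w)+g(t)a_t^*g(w)-g(1)a_tg(w')\\
&\qquad+\sum_{w=vx,\ v\neq1}\varsigma(v,x)\tau(v^{-1})g(x)+\sum_v(\D_sV)_v\,g(v^{-1}w).
\end{align*}
Suppose that $g(w)=(\id\otimes\tau)(\G(z)w^{-1})$. Then $\F(g,z;\tau)(1)=0$, because $\Lambda\G=1$. Since $\partial_s\G=\G a_ss\otimes\G-\G a_{s^{-1}}\otimes s^{-1}\G$, we also have
\begin{equation}\label{eq:FisSD}
\F(g,z;\tau)(w)=\SD^\tau_{t^{-1}}\big(\G(z)w^{-1}\big),\qquad w\neq1.
\end{equation}
In particular, the function
\[
g_z(w)=(\id\otimes\tau_V)(\G(z)w^{-1})
\]
solves $\F(g_z,z;\tau_V)=0$ for nonreal $z$, by the Neumann series and analytic continuation. Note that $y(g_z)=\int(z-x)^{-1}\nu_V(\mathrm dx)$.

The map $\F$ is a polynomial in $(g,z)$. Its quadratic part in $g$ is given by the bounded symmetric bilinear map $\Q$ with
\[
\Q(g,g)(1)=0,\qquad\Q(g,g)(w)=g(t)a_t^*g(w)-g(1)a_tg(w').
\]
Its derivative in $z$ is $\J g$, the function equal to $Jg(1)$ at $1$ and to zero elsewhere. The last line in the definition of $\F$ is a linear operator on $\LL$ of norm at most $\|\tau-\tau_0\|+C\|V\|_1$. Similarly,
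\begin{equation}\label{eq:taudep}
\|\F(g,z;\tau)-\F(g,z;\tau')\|\leq\|\tau-\tau'\|\,\|g\|.
\end{equation}
Let $\Xi_z$ be the derivative of $\F(\,\cdot\,,z;\tau_V)$ at $g_z$. It plays the role of the fundamental operator of \cite{GN}.

We now fix $\xi\geq22m$ so that $\xi\geq4m\|M_{t^{-1}}a_t\|$ for all $t$ and all $z\geq E$. This is possible because the $M_s$ decrease in $z$. We also fix $b=2+\sum_w\|P_w\|\xi^{|w|}$.

\subsection{Zero potential}
For $V=0$ and $z>E$, the values $g_z(w)$ are uniformly bounded by Proposition \ref{prop:finite}. They converge as $z\downarrow E$, since $G(z)$ is monotone. So $g_z$ has a limit $g_E$ in $\LL$.

\begin{prop}\label{prop:fold}
Let $V=0$. For $z>E$, the operator $\Xi_z$ is invertible. The operator $\Xi_E$ is Fredholm of index zero, and its kernel is spanned by an element $\phi$ with $y(\phi)=1$. Its range contains neither $\J g_E$ nor $\Q(\phi,\phi)$.
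\end{prop}

\begin{proof}
Let $z\geq E$. The equations indexed by $|w|\leq1$ form a closed finite system:
\begin{equation}\label{eq:finite}
\Lambda_0(z)g(1)-\sum_sa_sg(s^{-1})=I,\qquad(1+g(t)a_t^*)g(t)=g(1)a_tg(1).
\end{equation}
So $\Xi_z$ is block triangular. Since $1+g_z(t)a_t^*=MM_{t^{-1}}^{-1}$, its diagonal block on the words of length at least two is
\[
h\mapsto MM_{t^{-1}}^{-1}\big(h(w)-M_{t^{-1}}a_th(w')\big).
\]
This block is invertible by our choice of $\xi$. Hence $\Xi_z$ is Fredholm of index zero, and an element of its kernel is determined by its values on $|w|\leq1$.

We claim that a deformation $g$ of the solution $g_z$ of \eqref{eq:finite} produces a deformation of the $M_s$ which solves the cavity equations and determines $g$. Put
\[
A=g(1),\qquad W_t=A^{-1}g(t)a_t^*,\qquad\tilde M_{t^{-1}}=(A^{-1}+W_t)^{-1}.
\]
At $\hbar=0$, these reduce to $M$, $a_tM_ta_t^*$ and $M_{t^{-1}}$. The second equation in \eqref{eq:finite} gives $g(t)=\tilde M_{t^{-1}}a_tA$ and
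\begin{equation}\label{eq:riccati}
W_t+W_tAW_t=a_tAa_t^*.
\end{equation}
Moreover,
\[
A=\tilde M_{t^{-1}}+g(t)a_t^*\tilde M_{t^{-1}}=\tilde M_{t^{-1}}+\tilde M_{t^{-1}}a_tAa_t^*\tilde M_{t^{-1}}.
\]
Hence $a_t^*\tilde M_{t^{-1}}a_t$ solves \eqref{eq:riccati} with $t^{-1}$ in place of $t$. At $\hbar=0$, the linearization of \eqref{eq:riccati} is $H\mapsto H+HMW_t+W_tMH$. It is invertible, because $MW_t$ and $W_tM$ have nonnegative spectrum. So the deformation solving \eqref{eq:riccati} is unique, and $W_s=a_s\tilde M_sa_s^*$ for all $s$. The first equation in \eqref{eq:finite} becomes $A^{-1}=\Lambda_0(z)-\sum_sW_s$. Therefore the $\tilde M_s$ solve the cavity equations, and they determine $A$ and $g(t)$. This proves the claim.

By Lemma \ref{lem:radius} and Proposition \ref{prop:simple}, it follows that $\ker\Xi_z=0$ for $z>E$, and that $\dim\ker\Xi_E\leq1$. By Corollary \ref{cor:jets}, $\J g_E$ is not in the range of $\Xi_E$, and neither is $\Q(\phi,\phi)$ for a nonzero $\phi$ in the kernel.

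It remains to find $\phi$. By \eqref{eq:GG}, the values of $\partial_zg_z/y_0'(z)$ are uniformly bounded. So this family has a limit point $\phi\in\LL$ as $z\downarrow E$, and $y(\phi)=1$. Differentiating the equation gives $\Xi_z\partial_zg_z=-\J g_z$, and $1/y_0'(z)$ has a finite limit by monotonicity. Thus $\Xi_E\phi$ is a multiple of $\J g_E$, and must vanish.
\end{proof}

\subsection{The spectral curve}
We write $\kappa=z-E_V$, and $\sqrt\kappa$ for the principal branch.

\begin{thm}\label{thm:curve}
Let $\deg V\leq d$ and let $\|V\|_1$ be small enough. There are $g_*,\phi\in\LL$, $\alpha>0$ and $\zeta\in\LL^*$, with $y_*:=y(g_*)$ real and $y(\phi)=1$, such that the following hold.
\begin{enumerate}
\item Near $E_V$, the function $g_z$ is a convergent power series in $\sqrt\kappa$:
\[
g_z=g_*-\alpha\sqrt\kappa\,\phi+O(|\kappa|).
\]
\item The derivative $\Xi$ of $\F(\,\cdot\,,E_V;\tau_V)$ at $g_*$ satisfies $\|h-y(h)\phi\|\leq C\|\Xi h\|$ for all $h\in\LL$.
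\item We have $\zeta\circ\Xi=0$, $\zeta(\J g_*)=1$ and $\gamma:=\zeta(\Q(\phi,\phi))=-\alpha^{-2}$.
\item The operator $\Xi_z$ is invertible for every $z\in(E_V,b]$.
\end{enumerate}
\end{thm}

\begin{proof}
For $V=0$, Proposition \ref{prop:fold} shows that the map $(g,z)\mapsto(\F(g,z;\tau_0),y(g))$ has invertible derivative at $(g_E,E)$. By Lemma \ref{lem:trace}, switching on $V$ adds to $\F$ a linear operator of norm $O(\|V\|_1)$. So, in a fixed neighbourhood of $(g_E,E)$, the zeros of $\F$ form an analytic curve
\[
y\mapsto\big(g^V(y),z^V(y)\big),
\]
which converges locally uniformly to the curve for $V=0$ as $V\to0$.

Differentiate $\F=0$ twice along the curve for $V=0$. By Proposition \ref{prop:fold}, $z^0$ has a nondegenerate critical point at $y(g_E)$. Thus $z^V$ has a unique nearby critical point $y_*$, and it is nondegenerate. Put $E_*=z^V(y_*)$ and $g_*=g^V(y_*)$. Over a fixed disc $\mathbb D$ centred at $E$, the curve consists of two branches
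\[
A^V(z)\pm A_1^V(z)\sqrt{z-E_*},
\]
where $A^V,A_1^V$ are holomorphic, converge as $V\to0$, and $y(A_1^V(E_*))\neq0$. Choose the sign of $A_1^0$ so that, for $V=0$, $g_z$ is the branch with the plus sign.

As $V\to0$, the function $g_z$ converges locally uniformly off the real axis. So, for small $V$, it coincides with the plus branch near a fixed pair of conjugate nonreal points of $\mathbb D$. By analytic continuation,
\[
\big(y(g_z)-y(A^V(z))\big)^2=y(A_1^V(z))^2(z-E_*)\quad\text{on }\mathbb D\setminus\R.
\]
The square of a holomorphic function has no simple zero, so $E_*$ is real. Consequently $g_z$ is the plus branch on all of $\mathbb D\setminus(-\infty,E_*]$.

On the part of $(E,b]$ which stays away from $E$, the operator $\Xi_z$ is invertible when $V=0$. The implicit function theorem then gives, for small $V$, an analytic solution on a fixed complex neighbourhood of this interval, with invertible linearization. Comparison at nonreal points shows again that it is $g_z$. Hence $\nu_V$ has no mass to the right of $E_*$, and $E_*=E_V$.

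The expansion of $y(g_z)$ in $\sqrt\kappa$ has real coefficients, and $y(g_z)$ is decreasing for $z>E_V$. This proves (1), with $\phi=(g^V)'(y_*)$. Part (4) follows as well, since in $\mathbb D$ the linearization is singular only where $(z^V)'=0$.

Finally, the derivative $(h,\dot z)\mapsto(\Xi h+\dot z\J g_*,y(h))$ is invertible and $\Xi\phi=0$. This gives (2). Let $\zeta(f)$ be the $\dot z$-component of the preimage of $(f,0)$. Then $\zeta\circ\Xi=0$ and $\zeta(\J g_*)=1$. Apply $\zeta$ to the identity
\begin{equation}\label{eq:taylor}
\F(g_*+h,z;\tau_V)=\Xi h+\kappa\J(g_*+h)+\Q(h,h)
\end{equation}
with $h=g_z-g_*$. The terms of order $\kappa$ give $1+\alpha^2\gamma=0$.
\end{proof}

Part (1) of Theorem \ref{thm:main} follows by Stieltjes inversion.

\section{Matrix model solutions of the SD equations}\label{sec:matrix}

Fix $V$ as in Theorem \ref{thm:curve}. From now on, $G$ and $\G$ are evaluated at $\mathbf U$. Put
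\[
\hat g_z(w)=(\id\otimes\tr)(\G(z)w^{-1}),\qquad\hat y(z)=y(\hat g_z)=\frac1N\sum_j\frac1{z-\lambda_j}.
\]
Write $\zeta(h)=\sum_w\Tr\zeta_wh(w)$, so that $\|\zeta_w\|\leq C\xi^{-|w|}$. Let $D_z=\F(\hat g_z,z;\hat\tau)$. We have $D_z(1)=0$. By \eqref{eq:IBP} and \eqref{eq:FisSD},
\begin{equation}\label{eq:IBPzeta}
\E\big[\zeta(D_z)\Phi+\X_\zeta\Phi\big]=0,\qquad\X_\zeta=\sum_{w\neq1}\X_{t^{-1},p_w},\quad p_w=\sum_{a,a'}(\zeta_w)_{a'a}\G(z)_{aa'}w^{-1}.
\end{equation}

\subsection{The error in the equations}
We measure the error against two random quantities:
\[
\Theta_z=1+N^{-4/3}\sum_j|z-\lambda_j|^{-2},\qquad\rho_z=1+N^{1/3}\big(\|\hat g_z-g_*\|+|\kappa|+\|\hat\tau-\tau_V\|\big).
\]

\begin{lem}\label{lem:error}
Let $c_0>0$. Uniformly for $z$ in a bounded set with $|\Im z|\geq c_0N^{-2/3}$, there are random variables $Y_z=O(1)$ such that
\[
\|D_z\|\leq Y_zN^{-5/12}\Theta_z,\qquad|\zeta(D_z)|\leq Y_zN^{-2/3}\rho_z^{1/2}\Theta_z,\qquad\|\hat\tau-\tau_V\|\leq Y_zN^{-1}.
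\]
\end{lem}

\begin{proof}
We drop the index $z$. By \eqref{eq:GG}, each entry $p$ of $\G w^{-1}$ satisfies $\|p\|\leq CN^{2/3}$ and $\tr p^*p\leq CN^{1/3}\Theta$. Let $\X$ be $\X_{s,p}$ or $\X_\zeta$. The Cauchy-Schwarz inequality gives, for $x\in F$,
\begin{equation}\label{eq:derivs}
\begin{aligned}
\|\hat g(x)\|&\leq CN^{1/6}\Theta^{1/2},&\|\X\hat g(x)\|&\leq C(1+|x|)N^{-1}\Theta,\\
|\X\hat\tau(x)|&\leq C|x|N^{-11/6}\Theta^{1/2},&|\X\Theta|&\leq CN^{-2/3}\Theta.
\end{aligned}
\end{equation}
Hence $\|\X D(w)\|\leq C(1+|w|)^2N^{-5/6}\Theta^{3/2}$. We may therefore apply Lemma \ref{lem:moment}(2) to each entry of $D(w)$, with $\sigma=C'(1+|w|)N^{-5/12}\Theta$ and $C'$ large. Summing over $w$ with the weights $\xi^{-|w|}$ gives the first bound.

For the second bound we use the cancellation $\zeta\circ\Xi=0$. It shows that the derivative of $\zeta\circ\F$ in $g$, taken at $(\hat g,z;\hat\tau)$, has norm at most $CN^{-1/3}\rho$. Together with \eqref{eq:taudep} and \eqref{eq:derivs}, this gives
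\[
|\X\zeta(D)|\leq CN^{-1/3}\rho\,\|\X\hat g\|+C\|\hat g\|\,\|\X\hat\tau\|\leq CN^{-4/3}\rho\,\Theta.
\]
Also $|\X\rho|\leq CN^{-2/3}\Theta$. So Lemma \ref{lem:moment}(2) applies with $\sigma=C'N^{-2/3}\rho^{1/2}\Theta$. The third bound is Lemma \ref{lem:trace}.
\end{proof}

\subsection{Approaching the edge from outside}
Consider the points
\[
z_j=E_V+(j+\mathrm i)N^{-2/3},\qquad1\leq j\leq j_N:=\lfloor(b-E_V)N^{2/3}\rfloor,
\]
and put $\Delta_j=\hat g_{z_j}-g_{z_j}$. Let $\mathcal A_K$ be the event that $Y_{z_j}\leq j^{1/16}$ for all $K\leq j\leq j_N$. By Markov's inequality and a union bound,
\begin{equation}\label{eq:AK}
\mu_N^V(\mathcal A_K^c)\leq C_qK^{-q}\quad\text{for every }q.
\end{equation}

\begin{prop}\label{prop:outside}
There are constants $K_0,C_1$ such that, for $K_0\leq K\leq j\leq j_N$, we have on $\mathcal A_K$
\[
\|\Delta_j\|\leq C_1j^{-1/16}N^{-1/3}\leq N^{-1/3}.
\]
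\end{prop}

\begin{proof}
We use downward induction on $j$. By our choice of $b$, the Neumann series expresses $\G(z_{j_N})$ as $\sum_x\G_xx$ with $\sum_x\|\G_x\|\xi^{|x|}\leq C$. So $\|\Delta_{j_N}\|\leq C\|\hat\tau-\tau_V\|\leq Cj_N^{1/16}/N$, which starts the induction.

Suppose that $\|\Delta_{j+1}\|\leq N^{-1/3}$. Theorem \ref{thm:curve} gives $\|\partial_zg_z\|\leq C|\kappa|^{-1/2}$ in the region under consideration. Hence
\begin{equation}\label{eq:det}
|\Im y(g_{z_j})|+|\Im y(g_{z_{j+1}})|+\|g_{z_j}-g_{z_{j+1}}\|\leq Cj^{-1/2}N^{-1/3}.
\end{equation}
Thus $|\Im\hat y(z_{j+1})|\leq CN^{-1/3}$, which means that $\Theta_{z_{j+1}}\leq C$. Since $|z_{j+1}-\lambda|\leq2|z_j-\lambda|$ for real $\lambda$, also $\Theta_{z_j}\leq C$. The resolvent identity and \eqref{eq:GG} give
\begin{equation}\label{eq:compare}
\|\hat g_z-\hat g_{z'}\|\leq CN^{1/3}|z-z'|\,(\Theta_z\Theta_{z'})^{1/2}.
\end{equation}
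We conclude that $\|\Delta_j\|\leq C_0N^{-1/3}$ and $\rho_{z_j}\leq Cj^{1/2}$, with constants independent of $K_0$ and $C_1$.

Write $z=z_j$, $\Delta=\Delta_j$ and $D'=\F(\hat g_z,z;\tau_V)$. By Lemma \ref{lem:error} and \eqref{eq:taudep},
\[
\|D'\|\leq Cj^{1/16}N^{-5/12}\leq Cj^{-1/16}N^{-1/3},\qquad|\zeta(D')|\leq Cj^{5/16}N^{-2/3},
\]
where we used $j\leq CN^{2/3}$. Subtracting the equation satisfied by $g_z$ gives
\[
D'=\Xi_z\Delta+\Q(\Delta,\Delta)=\Xi\Delta+\kappa\J\Delta+\Q\big(\Delta,\Delta+2(g_z-g_*)\big).
\]

Let $\delta>0$ be small, and suppose first that $|\kappa|\leq\delta$. Note that $\|\Delta\|\leq C_0j^{-1/2}|\kappa|^{1/2}$. Parts (1) and (2) of Theorem \ref{thm:curve} give
\[
\|\Delta-y(\Delta)\phi\|\leq C\big(\|D'\|+|\kappa|^{1/2}\|\Delta\|\big).
\]
Applying $\zeta$ to the equation, we then find
\[
\big|\zeta(D')+2\alpha\gamma\sqrt\kappa\,y(\Delta)\big|\leq C|\kappa|^{1/2}\|D'\|+C\big(|\kappa|+\|\Delta\|\big)\|\Delta\|.
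\]
Combining these two estimates,
\[
\|\Delta\|\leq C\big(|\kappa|^{-1/2}|\zeta(D')|+\|D'\|\big)+C\big(\delta^{1/2}+K_0^{-1/2}\big)\|\Delta\|.
\]
We fix $\delta$ small and take $K_0$ large, so as to absorb the last term. Since $|\kappa|^{-1/2}|\zeta(D')|\leq Cj^{-3/16}N^{-1/3}$, the required bound follows.

If $|\kappa|\geq\delta$, then $\Xi_z^{-1}$ is uniformly bounded for large $N$, by Theorem \ref{thm:curve}(4). So $\|\Delta\|\leq C(\|D'\|+\|\Delta\|^2)$, and the bound follows again. In both cases we may assume that $N$ is large, because $K_0\leq j_N$. Finally, we enlarge $K_0$ so that $C_1K_0^{-1/16}\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
An eigenvalue within $N^{-2/3}$ of $\Re z_j$ forces $|\Im\hat y(z_j)|\geq\frac12N^{-1/3}$. On $\mathcal A_K$, with $K$ large and $K\leq j\leq j_N$, this contradicts Proposition \ref{prop:outside} and \eqref{eq:det}. Since $\lambda_1\leq b-2$ always holds, the claim follows from \eqref{eq:AK}.
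\end{proof}

\subsection{The microscopic scale}
Fix a compact set $\mathcal K\subset\C\setminus\R$. In the rest of this section, $z,z'$ range over $E_V+N^{-2/3}\mathcal K$, and all estimates are uniform in them. Put $\theta(z)=\hat y(z)-y_*$.

\begin{prop}\label{prop:micro}
We have $\Theta_z=O(1)$, $\|\hat g_z-g_*\|=O(N^{-1/3})$, and
\[
\zeta(D_z)=\gamma\big(\theta(z)^2-\alpha^2\kappa\big)+O(N^{-3/4}).
\]
\end{prop}

\begin{proof}
For real $\lambda$ we have $|z_K-\lambda|\leq CK|z-\lambda|$. On $\mathcal A_K$, Proposition \ref{prop:outside} and \eqref{eq:compare} therefore give $\Theta_z+\rho_z\leq CK^2$. This holds for $K_0\leq K\leq j_N$, and $\Theta_z+\rho_z\leq CN$ always. So \eqref{eq:AK} shows that $\Theta_z$ and $\rho_z$ are $O(1)$.

By Lemma \ref{lem:error} and \eqref{eq:taudep}, $\F(\hat g_z,z;\tau_V)=D_z+O(N^{-1})=O(N^{-5/12})$. Now \eqref{eq:taylor} and Theorem \ref{thm:curve}(2) give
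\[
\hat g_z-g_*=\theta(z)\phi+O(N^{-5/12}).
\]
Insert this into \eqref{eq:taylor} and apply $\zeta$.
\end{proof}

We also need products of two resolvents. The basic one is
\[
\mathcal G(z,z')=\frac1N\Tr G(z)G(z')=-\frac{\theta(z)-\theta(z')}{z-z'},
\]
which is $O(N^{1/3})$.

\begin{prop}\label{prop:two}
For fixed $A\in\Mat_k(\C)$ and $|x|\leq1$, the function
\[
h(w)=(\id\otimes\tr)\big(\G(z')(A\otimes x^{-1})\G(z)w^{-1}\big)
\]
satisfies $\|h-\Tr(A\phi(x))\,\mathcal G(z,z')\,\phi\|=O(N^{1/4})$.
\end{prop}

\begin{proof}
By Cauchy-Schwarz, $\sup_w\|h(w)\|=O(N^{1/3})$. Put $D^{(2)}(1)=0$ and, for $w\neq1$,
\[
D^{(2)}(w)=\SD^{\hat\tau}_{t^{-1}}\big(\G(z')(A\otimes x^{-1})\G(z)w^{-1}\big).
\]
We expand this by the product rule. The two resolvents contribute
\[
\hat g_{z'}(t)a_t^*h(w)-\hat g_{z'}(1)a_th(w')+h(t)a_t^*\hat g_z(w)-h(1)a_t\hat g_z(w').
\]
The word $w^{-1}$ and the potential contribute the linear part of $\F(\,\cdot\,;\hat\tau)$ applied to $h$. The letter $x^{-1}$ contributes at most one product of a value of $\hat g_{z'}$ and a value of $\hat g_z$, and this term is $O(1)$ in $\LL$.

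By Proposition \ref{prop:micro} and Lemma \ref{lem:trace}, replacing $\hat g_z,\hat g_{z'}$ by $g_*$ and $\hat\tau$ by $\tau_V$ also costs $O(1)$. Moreover $(\Xi h)(1)=O(1)$, because $\Lambda(z')\G(z')=1$. Hence $\|\Xi h-D^{(2)}\|=O(1)$.

The vector fields attached to $D^{(2)}$ by \eqref{eq:IBP} contain one more resolvent than those in \eqref{eq:derivs}, which costs a factor $N^{2/3}$. For them, uniformly in $v\in F$, we have
\[
\X\hat\tau(v)=O(|v|N^{-7/6}),\quad\X\hat g(v)=O((1+|v|)N^{-1/3}),\quad\X h(v)=O((1+|v|)N^{1/3}).
\]
As $\hat g(v)=O(N^{1/6})$, it follows that $\X D^{(2)}(w)=O((1+|w|)^2N^{1/2})$. Lemma \ref{lem:moment}(1) gives $\|D^{(2)}\|=O(N^{1/4})$. By Theorem \ref{thm:curve}(2),
\begin{equation}\label{eq:hphi}
h=y(h)\phi+O(N^{1/4}).
\end{equation}

Finally, $y(h)=\Tr Ah_1(x)$, where $h_1(w)=(\id\otimes\tr)(\G(z)J\G(z')w^{-1})$. The estimate \eqref{eq:hphi} applies to $h_1$ as well, and $y(h_1)=\mathcal G(z,z')$.
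\end{proof}

\subsection{The loop equations}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
We compute the action on $\hat y(z')$ of the vector field $\X_\zeta$ attached to $z$ in \eqref{eq:IBPzeta}. Since $\G(z')J\G(z')=-\partial_{z'}\G(z')$,
\[
\X_\zeta\hat y(z')=-\frac1{N^2}\,\partial_{z'}\sum_{w\neq1}(\Tr\otimes\tr)\Big(\G(z')\big(a_t^*\otimes t^{-1}p_w-a_t\otimes p_wt\big)\Big).
\]
In terms of entries, Proposition \ref{prop:two} says that
\[
\tr\big(\G(z')_{ab}\,x^{-1}\G(z)_{a'b'}\,w^{-1}\big)=\phi(x)_{a'b}\,\phi(w)_{ab'}\,\mathcal G(z,z')+\text{error},
\]
where the errors, summed over $w$ with the weights $\xi^{-|w|}$, are $O(N^{1/4})$. Apply this with the pairs of words $(t,w)$ and $(1,w')$. Up to $O(N^{1/4})$, the sum over $w$ above equals
\[
\mathcal G(z,z')\sum_{w\neq1}\Tr\zeta_w\big(\phi(t)a_t^*\phi(w)-\phi(1)a_t\phi(w')\big)=\gamma\,\mathcal G(z,z').
\]
This is the same constant $\gamma=\zeta(\Q(\phi,\phi))$ as in Proposition \ref{prop:micro}. By Cauchy's formula, differentiating the error in $z'$ costs a factor $N^{2/3}$. Therefore
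\begin{equation}\label{eq:Xy}
\X_\zeta\theta(z')=\frac\gamma{N^2}\,\partial_{z'}\frac{\theta(z)-\theta(z')}{z-z'}+O(N^{-13/12}).
\end{equation}

Now put $\ell=(\alpha N)^{-2/3}$ and $x_j=(\lambda_j-E_V)/\ell$, and define
\[
f_N(\omega)=-N\ell\,\theta(E_V+\ell\omega)=N\ell y_*+\sum_j\frac1{x_j-\omega}.
\]
By Proposition \ref{prop:micro}, $f_N(\omega)=O(1)$. Use \eqref{eq:IBPzeta} with $z=E_V+\ell\omega$ and $\Phi=\prod_{j=1}^rf_N(\omega_j)$, and multiply by $(N\ell)^2/\gamma$. As $\alpha^2N^2\ell^3=1$, Proposition \ref{prop:micro} and \eqref{eq:Xy} give
\[
\E\bigg[\big(f_N(\omega)^2-\omega\big)\prod_{j}f_N(\omega_j)+\sum_{j}\partial_{\omega_j}\frac{f_N(\omega)-f_N(\omega_j)}{\omega-\omega_j}\prod_{l\neq j}f_N(\omega_l)\bigg]=O(N^{-1/12}),
\]
uniformly on compact subsets of $\C\setminus\R$. By Theorem \ref{thm:BH}, the point process $\sum_j\delta_{x_j}$ converges vaguely in distribution to the Airy process. Part (2) of Theorem \ref{thm:main} shows that no point escapes to $+\infty$. Hence the $r$ largest points converge jointly.
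\end{proof}

\section{Consequences of the main result}\label{sec:conseq}

\subsection{Generic irreducibility: Proof of Proposition \ref{prop:generic}}
We use a standard device for group rings, which is to track the centre of a support in the Cayley tree. Let $c=\lambda-P$. It is not a unit, since the units of $L$ are the nonzero multiples of words. Suppose that $c=ab$, where $a$ and $b$ each involve at least two words.

Let $o$ and $r>0$ be the centre and the radius of the support of $b$. Thus $o$ is a vertex or the midpoint of an edge. In the sum $c=\sum_xa_x\,xb$, the support of $xb$ has centre $xo$. These centres are distinct, because $F$ acts freely on the tree. Let $j>0$ be the largest distance from $1$ to a centre $xo$ with $a_x\neq0$.

No word of length greater than $j+r$ occurs in the sum. A word $w$ of length $j+r$ can occur in $xb$ only if $xo$ is the point at distance $j$ from $1$ on the geodesic from $1$ to $w$. So there is no cancellation among such words. At least one of them occurs, since the support of $xb$ reaches distance $r$ from its centre in two different directions. Hence $j+r=l$.

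If $o$ is the midpoint of an edge labelled $u_i$, then every word of length $l$ in $c$ contains $u_i^{\pm1}$. This contradicts $c_{u_1^l}c_{u_2^l}\neq0$. If $o$ is a vertex, we may move a word from one factor to the other and assume that $o=1$. Then $1\leq j<l$, and $c_{xv}=a_xb_v$ for every reduced product $xv$ with $|x|=j$ and $|v|=l-j$. This gives
\[
c_{u_1^l}c_{u_2^l}=c_{u_1^ju_2^{l-j}}\,c_{u_2^ju_1^{l-j}},
\]
which again contradicts the hypothesis. \qed

\subsection{The operator norm: Proof of Corollary \ref{cor:norm}}
In the real vector space of selfadjoint polynomials of degree at most $l$, the conditions of Proposition \ref{prop:generic} hold outside a proper algebraic subset. Indeed, they hold for $\sum_i(u_i^l+u_i^{-l})$. They are also invariant under $P\mapsto-P$.

By Fubini's theorem in the constant term, for almost every $P$ the two ends of the spectrum in the regular representation have different absolute values. Replacing $P$ by $-P$ if necessary, we may assume that the upper end $E$ has the larger one, so that it equals the norm of $P$. Theorem \ref{thm:main}, applied with $V=0$ to $P$ and to $-P$, shows that $\|P(\mathbf U)\|=\lambda_1$ with probability tending to one. The claim is then part (3) of that theorem. \qed

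\end{document}
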